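\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\hl}{\hat{\ell}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Learning Polytopes on the Sphere:\\ Optimal Sample Size for Simplices and Parallelepipeds, and Polynomial Time for Balanced Facets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Polytope learning asks for an unknown polytope $P\subset\R^n$, given independent uniform points of $P$. For simplices and parallelepipeds, the known polynomial-time guarantees require far more points than are needed in principle. We close this gap: $O(n^2/\eps)$ points give relative volume error $\eps$ in polynomial time, and every algorithm needs $\Omega(n^2/\eps)$ points. A preconditioned $\ell_4$ objective on the unit sphere supplies a rough direction for each facet, and one linear program per facet turns that direction into an optimal estimate. With higher cumulants in place of the fourth, we also learn in polynomial time every polytope whose facets each subtend at least a $\gamma/n$ fraction of the volume, for any fixed $\gamma>0$. This answers a question of Goyal and Rademacher for that class of polytopes.
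\end{abstract}

\section{Introduction}

Polytope learning, the reconstruction of a polytope in $\R^n$ from uniformly random points inside it, goes back to Frieze, Jerrum and Kannan \cite{fjk}. General convex bodies require superpolynomially many points \cite{gr}. For polytopes with polynomially many facets a polynomial sample carries enough information, and Goyal and Rademacher \cite{gr} asked whether polynomial time is also enough. To our knowledge, a positive answer has been published for two such families: parallelepipeds \cite{fjk,nr} and simplices \cite{agr}. Both arise in applications where the number of points is the limiting resource.

\textbf{Cryptanalysis:} Signatures in the GGH and NTRU schemes leak points of a parallelepiped spanned by the secret basis. The sample size is the number of signatures an attacker must collect \cite{nr}.

\textbf{Spectral unmixing:} A pixel of a hyperspectral image is a convex combination of a few pure spectra. These spectra are the vertices of an unknown simplex \cite{najafi}.

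\textbf{Source separation:} A linear mixture of independent uniform sources fills a parallelepiped, whose edges are the mixing directions \cite{fjk}.

Existing methods are either efficient or nearly optimal in sample size, but not both. The algorithms of \cite{fjk,nr,agr} optimize a third or fourth moment and use a large polynomial number of points. Auddy and Yuan \cite{ay} showed that independent component analysis (ICA) is tractable from about $n^2$ samples, with error of order $\sqrt{n/N}$ in each direction from $N$ samples. Errors in different facets add up in volume, so this accuracy translates into $N$ of order $n^3/\eps^2$. Jia, Kothari and Vempala \cite{jkv} learn parallelepipeds from polynomially many corrupted points. On the statistical side, Najafi et al. \cite{najafi} proved that the smallest enclosing simplex needs only $O((n^2/\eps)\log(n/\eps))$ points. Computing that simplex is NP-hard in the worst case \cite{packer}, and their practical method is a heuristic. This leaves open whether such a sample size can be attained in polynomial time. Recent progress on intersections of halfspaces \cite{pv,dkm} concerns labeled examples, which are not available here.

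In this paper, we show that the sample complexity of simplices and parallelepipeds is $\Theta(n^2/\eps)$ and is attained in polynomial time (Theorems \ref{thm:upper} and \ref{thm:lower}). The upper bound removes the logarithm in \cite{najafi} as well. We then give a polynomial-time algorithm for all \emph{balanced} polytopes (Theorem \ref{thm:balanced}), a class that includes products of simplices and Birkhoff polytopes. We do not answer the question of \cite{gr} for polytopes with very small facets. Table \ref{tab:compare} summarizes the comparison.

\begin{table}[ht]
\caption{Number of points sufficient for error $\eps$}
\label{tab:compare}
\centering
\begin{tabular}{|c||c|c|c|}
\hline
& Bodies & Points & Polynomial time\\
\hline\hline
\cite{fjk,nr,jkv} & parallelepipeds & $\mathrm{poly}(n/\eps)$ & yes\\
\hline
\cite{agr} & simplices & $\mathrm{poly}(n/\eps)$ & yes\\
\hline
Inferred from \cite{ay,agr} & both & about $n^3/\eps^2$ & yes\\
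\hline
\cite{najafi} & simplices & $O((n^2/\eps)\log(n/\eps))$ & not known\\
\hline
Theorem \ref{thm:upper} & both & $O(n^2/\eps)$, optimal & yes\\
\hline
Theorem \ref{thm:balanced} & balanced polytopes & $\mathrm{poly}(n/\eps)$ & yes\\
\hline
\end{tabular}
\end{table}

Our starting point is the approach of Li and Bresler \cite{lb} to multichannel blind deconvolution. After preconditioning, the $\ell_4$ norm of the filtered data is uniformly close, up to an affine rescaling, to a rotated copy of $\norm{h}_4^4$ on the sphere. Its peaks therefore reveal the hidden directions. (The kurtosis criterion itself is older \cite{sw,fjk}.) We ask this objective only for constant accuracy, which $O(n^2)$ points provide. All further accuracy comes from the boundary of the polytope, where the error falls like $1/N$ rather than $1/\sqrt N$.

Several other tools are borrowed. The reduction of a simplex to ICA is from \cite{agr}. Our initialization combines cumulant eigenmatrices \cite{jade} with random contraction \cite{mss}, and is close in spirit to that of \cite{ay}. Linear programs for boundary estimation appear in nonregular regression \cite{smith}, and we control ours with the bound of Campi and Garatti \cite{cg}. The main new ingredients are a dimension-free conversion of cut-off mass into volume error (Lemma \ref{lem:volume}), and a refinement scheme that reaches a facet in a bounded number of rounds (Lemma \ref{lem:rounds}).

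Section \ref{sec:problem} sets up the problem and the objective, and Section \ref{sec:geometry} describes the geometry of the objective. Section \ref{sec:opt} contains the algorithm and the matching lower bound. Section \ref{sec:ext} treats balanced polytopes, and Section \ref{sec:concl} concludes. Lemmas are proved in the appendices.

We write $\norm{\cdot}$ for the Euclidean or operator norm, $\norm{\cdot}_F$ for the Frobenius norm, and $\norm{f}_\nu$ for the $L^2(\nu)$ norm. For a real random variable, $\norm{Y}_r$ is its $L^r$ norm. Positive constants $c,C$ may change from line to line, and are absolute outside Section \ref{sec:ext} and Appendix \ref{app:ext}. The standardized distance of a point $x$ from the mean of $\nu$ is
\[
d_\nu(x)=\sup_{\varphi\text{ affine}}|\varphi(x)-\E_\nu\varphi|/\sd_\nu(\varphi),
\]
where $\varphi$ is nonconstant on the support. The mean $\bar x$ of $k$ samples satisfies $\E\,d_\nu(\bar x)^2\le n/k$. As a subscript, a convex set stands for its uniform law.

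\section{Polytope Learning on the Sphere}\label{sec:problem}

\subsection{Problem Statement}

We observe independent points from the uniform law $\mu$ on a full-dimensional polytope $P\subset\R^n$, where $n\ge2$. The \emph{error} of a set $\hat P$ is $\vol(\hat P\triangle P)/\vol(P)$. It bounds the total variation distance between the two uniform laws. We work with real arithmetic, and count eigendecompositions and linear programs of polynomial size as polynomial-time operations.

Log-concavity is preserved by affine maps and by conditioning on convex sets. We also use the following facts.
\begin{itemize}
\item[(F1)] Let $Y$ be real and log-concave with standard deviation $\sigma$. Its density is at most $1/\sigma$ everywhere and at least $1/(8\sigma)$ at the mean. Also, $\Prob(Y\le\E Y)\ge1/e$ and $\Prob(|Y|>t\norm{Y}_2)\le e^{1-t}$ \cite{lv}. Hence $\norm{Y}_2\le C\norm{Y}_1$.
\item[(F2)] An isotropic log-concave density on $\R^2$ is at most $Ce^{-c\norm{x}}$ \cite{klt}.
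\item[(F3)] A polynomial $f$ of degree $k$ in a log-concave vector satisfies $\norm{f}_r\le(Cr)^k\norm{f}_2$ for $r\ge2$ \cite{cw}.
\item[(F4)] An affine function on a $k$-dimensional convex body $K$ satisfies $\sup_K|\varphi|\le(k+1)\norm{\varphi}_K$. This restates the bound $d_K\le\sqrt{k(k+2)}$ on $K$ from \cite{kls}.
\end{itemize}

\subsection{Smooth Formulation}

Simplices and parallelepipeds both reduce to the model $Z=BS$. Here $B\in\R^{d\times d}$ is invertible, and the entries of $S$ are i.i.d., symmetric and log-concave, with variance $1$ and fourth moment $3+\kappa$.
\begin{itemize}
\item[$\circ$] For a parallelepiped $P=x_0+B[-\sqrt3,\sqrt3]^n$, take two points $X,X'$ and set $Z=(X-X')/\sqrt2$. Then $d=n$ and $\kappa=-3/5$.
\item[$\circ$] For a simplex with vertices $v_1,\dots,v_{n+1}$, let $B$ have columns $(v_i,1)$. Set $\tilde X=\Gamma\cdot(X,1)$, where $\Gamma$ is an independent $\mathrm{Gamma}(n+1)$ variable. Then $B^{-1}\tilde X$ has i.i.d.\ standard exponential entries \cite{agr}. With $Z=(\tilde X-\tilde X')/\sqrt2$, we have $d=n+1$ and $\kappa=3$.
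\end{itemize}

Given $Z_1,\dots,Z_N$, define the preconditioner $R=(\frac1N\sum_jZ_jZ_j^\top)^{-1/2}$ and put $Y_j=RZ_j$. Our objective is
\[
\Phi(h)=\frac1\kappa\Bigl(\frac1N\sum_{j=1}^N\ip{h}{Y_j}^4-3\Bigr),\qquad\norm{h}=1.
\]
It is the restriction of a quadratic form on symmetric matrices. Indeed, $\Phi(h)=\ip{hh^\top}{\cK(hh^\top)}$, where
\begin{equation}\label{eq:K}
\cK(G)=\frac1\kappa\Bigl(\frac1N\sum_{j=1}^N\ip{G}{W_j}W_j-2G\Bigr),\qquad W_j=Y_jY_j^\top-I.
\end{equation}
Operator norms of such maps are taken with respect to the Frobenius norm.

\section{Global Geometric View}\label{sec:geometry}

\subsection{Main Result}

With $O(d^2)$ samples, the high ground of $\Phi$ consists of $2d$ small caps, one for each signed source.

\begin{theorem}\label{thm:geometry}
There is a constant $C_1\ge2$ for which the following holds. Let $0<\eta\le10^{-2}$ and $N\ge C_1d^2/\eta^2$. With probability at least $0.99$, we have $RB=QA$, where $Q=[q_1,\dots,q_d]$ is orthogonal, $A$ is symmetric, and
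\begin{equation}\label{eq:geometry}
\norm{A-I}\le\eta/\sqrt d,\qquad\norm{\cK-\cD}\le\eta,\qquad\cD(G):=\sum_i(q_i^\top Gq_i)\,q_iq_i^\top.
\end{equation}
On this event, every unit vector $h$ satisfies:
\begin{itemize}
\item[$\circ$] $|\Phi(h)-\norm{Q^\top h}_4^4|\le\eta$.
\item[$\circ$] If $\Phi(h)\ge1-2\eta$, then $h$ is within $\sqrt{6\eta}$ of some $\pm q_i$.
\item[$\circ$] If $\ip{h}{q_i}^4\ge1-\eta$ for some $i$, then $\Phi(h)\ge1-2\eta$.
\end{itemize}
\end{theorem}

At a random point of the sphere, $\norm{Q^\top h}_4^4$ is of order $1/d$, far below the error $\eta$. The theorem therefore gives no control of gradient ascent from a random start. In Section \ref{sec:opt}, we reach the caps by a gradient step on the quadratic form instead.

\subsection{Proof of the Main Result}

Let $\Sigma=\frac1N\sum_jS_jS_j^\top$ and $A=\Sigma^{-1/2}$. The matrix $Q=RB\Sigma^{1/2}$ is orthogonal. Rotating the data, we may assume that $Q=I$, so that $\cD$ is the projection onto diagonal matrices. Put $z_j=S_jS_j^\top-I$ and $\tau=d/\sqrt N$.

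\textbf{The expected objective.} Independence gives $\E\ip{G}{z}^2=2\norm{G}_F^2+\kappa\sum_iG_{ii}^2$, that is,
\begin{equation}\label{eq:pop}
\E\,z\otimes z=2\,\Id+\kappa\cD.
\end{equation}

\textbf{Deviation from the expectation.} The next bounds lose no logarithmic factor.

\begin{lemma}\label{lem:conc}
If $N\ge2d^2$, then with probability at least $0.99$,
\[
\norm{\Sigma-I}\le C\tau/\sqrt d,\qquad\Bigl\|\frac1N\sum_jz_j\otimes z_j-\E\,z\otimes z\Bigr\|\le C\tau.
\]
\end{lemma}

\textbf{Effect of the preconditioner.} Let $\cA(G)=AGA$ and $\bar z=\Sigma-I$. Since $W_j=\cA(z_j-\bar z)$,
\[
\frac1N\sum_jW_j\otimes W_j=\cA\Bigl(\frac1N\sum_jz_j\otimes z_j-\bar z\otimes\bar z\Bigr)\cA.
\]
Lemma \ref{lem:conc} gives $\norm{\cA-\Id}\le C\tau/\sqrt d$ and $\norm{\bar z}_F\le C\tau$. With \eqref{eq:pop}, this yields $\norm{\cK-\cD}\le C\tau$, and \eqref{eq:geometry} follows for large $C_1$.

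Evaluating at $hh^\top$ gives the first and third properties. If $\Phi(h)\ge1-2\eta$, then $\max_ih_i^2\ge\norm{h}_4^4\ge1-3\eta$, which gives the second.

\section{Optimization Method}\label{sec:opt}

\subsection{Guaranteed Two-Stage Algorithm}

Fix a small absolute constant $\eta$ and large constants $C_2,C_3$. Let $N_0=\lceil C_1d^2/\eta^2\rceil$ and $N_1=\lceil C_2n^2/\eps\rceil$. Every draw below uses fresh points.

\medskip\noindent\textbf{Algorithm 1.}
\begin{enumerate}
\item From $N_0$ vectors $Z_j$, compute $R$, $\Phi$ and $\cK$. Let $\Pi$ be the projection onto the eigenspaces of $\cK$ with eigenvalue above $1/2$.
\item From $N_0$ further vectors and the same $R$, form $\cK'$ by \eqref{eq:K}. Repeat the following $\lceil C_3d^8\rceil$ times. Draw a standard Gaussian $G$ in the range of $\Pi$, and let $h$ be a unit eigenvector for the largest eigenvalue of $\cK'(G)$. Keep $h$ if $\Phi(h)\ge1-2\eta$ and $|\ip{h}{h'}|<1/2$ for all $h'$ kept earlier.
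\item Draw a set $X_0$ of $N_0$ points of $P$, and let $o$ be its mean. Convert each kept $h$ into directions. For a parallelepiped, use both $\pm R^{-1}h$. For a simplex, first choose the sign of $h$ so that $\xi=\ip{h}{R\tilde X}$ has positive skewness, estimated by averaging $(\xi-\xi')^2(\xi-\xi'')$ over $N_0$ triples. Then write $R^{-1}h=(u,t)\in\R^n\times\R$ and use the direction $to-u$.
\item Draw a set $X_1$ of $N_1$ points of $P$. For each direction $D$, solve
\begin{equation}\label{eq:lp}
\max_y\ \ip{y}{D}\quad\text{s.t.}\quad\ip{y}{x-o}\le1\ \text{ for all }x\in X_0\cup X_1,
\end{equation}
breaking ties lexicographically, and put $\hl(x)=1-\ip{y}{x-o}$. Output the intersection $\hat P$ of the halfspaces $\{\hl\ge0\}$.
\end{enumerate}

\begin{theorem}\label{thm:upper}
Let $P$ be a simplex or a parallelepiped, of known type, and let $0<\eps<1$. Algorithm 1 uses $O(n^2/\eps)$ points and runs in time polynomial in $n$ and $1/\eps$. With probability at least $0.9$, its output has error at most $\eps$ and has no more facets than $P$. In particular, for a simplex the output is a simplex.
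\end{theorem}

The constants do not depend on the shape or conditioning of $P$. No algorithm, efficient or not, improves the order of the sample size.

\begin{theorem}\label{thm:lower}
There are constants $n_0,\eps_0,c>0$ such that the following holds for $n\ge n_0$ and $\eps\le\eps_0$. Any estimator that has error at most $\eps$ with probability at least $1/2$ on every simplex in $\R^n$ uses at least $cn^2/\eps$ points. The same holds for parallelepipeds.
\end{theorem}

\subsection{Proof of the Algorithm Guarantees}

The first lemma shows that the search on the sphere visits every pair of opposite caps.

\begin{lemma}\label{lem:search}
With probability at least $0.97$, \eqref{eq:geometry} holds and Step 2 keeps exactly $d$ vectors, one within $\sqrt{6\eta}$ of $\pm q_i$ for each $i$.
\end{lemma}

For a facet $F$ and an interior point $o$, let $w_F=\vol(\mathrm{conv}(o,F))/\vol(P)$. These weights sum to one. Call a point $z$ in the hyperplane of $F$ \emph{central} if $d_F(z)\le1/10$.

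\begin{lemma}\label{lem:central}
Given the event of Lemma \ref{lem:search}, the following holds with probability at least $0.98$. Step 3 produces exactly one direction $D_F$ per facet $F$. The ray from $o$ along $D_F$ meets the hyperplane of $F$ at a central point, and $w_F\ge1/(4n)$.
\end{lemma}

The next two lemmas hold for every polytope. The first says that a solution of \eqref{eq:lp} cuts off little of $P$.

\begin{lemma}\label{lem:cut}
Let $X_0\subset P$ span $\R^n$ affinely and have mean $o$. Fix $D$, and let $X_1$ consist of $N$ independent uniform points. For $p\ge2n/N$, the solution of \eqref{eq:lp} satisfies $\Prob[\mu(\hl<0)>p]\le e^{-Np/8}$.
\end{lemma}

The second says that, when the direction is central, the volume added outside $P$ is at most a constant times the volume cut off.

\begin{lemma}\label{lem:volume}
For each facet $F$, let $\hl_F$ be affine with $\hl_F(o)=1$, and suppose that $\hl_F(z_F)\le0$ at a central point $z_F$. Suppose also that $p_F:=\mu(\hl_F<0)\le w_F/300$. Then $\bigcap_F\{\hl_F\ge0\}$ has error at most $750\sum_Fp_F$.
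\end{lemma}

\begin{IEEEproof}[Proof of Theorem \ref{thm:upper}]
The sample size and running time are clear from the description. Condition on the events of Lemmas \ref{lem:search} and \ref{lem:central}.

Let $\ell_F$ be the affine function that vanishes on $F$ and equals $1$ at $o$. It is feasible in \eqref{eq:lp}. Optimality gives $\hl_F\le\ell_F$ on the ray along $D_F$, so $\hl_F(z_F)\le0$ at the central point.

There are at most $2n$ facets. By Lemma \ref{lem:cut}, with probability at least $1-2ne^{-8n}$, every facet has
\[
p_F\le64n/N_1\le64\eps/(C_2n).
\]
For large $C_2$ this is below $w_F/300$, and Lemma \ref{lem:volume} bounds the error by $\eps$. Finally, an intersection of $n+1$ halfspaces with finite positive volume is a simplex.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:lower}]
We construct $e^{cn^2}$ well-separated bodies, such that one point carries only $O(\eps)$ information about which body was chosen.

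\textbf{Construction.} Let $k$ be the largest even integer at most $n/2$. Put $I=\{1,\dots,k\}$ and $J=\{k+1,\dots,2k\}$. For $0<t\le1$ and a sign matrix $\Omega\in\{\pm1\}^{(k/2)\times(k/2)}$, let
\[
V=\frac t{\sqrt k}\,\Omega\otimes\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
\]
The rows $v_i$ of $V$ have norm $t$, and all row and column sums vanish. The shear $T_V$ that replaces $x_I$ by $x_I+Vx_J$ preserves volume and the sum of the coordinates.

By the Gilbert--Varshamov bound, there are $M\ge e^{k^2/32}$ sign matrices, any two of which differ in at least a quarter of their entries. For two of them,
\[
\sum_i\norm{v_i-v_i'}\ge\frac1{2t}\sum_i\norm{v_i-v_i'}^2\ge kt/2.
\]

The parallelepipeds are $P_V=T_V[0,1]^n$. The simplices are $P_V=T_V\{x\in\R_+^{n+1}:\sum_ix_i=1\}$. We let the estimator observe $T_VS$, where $S$ has i.i.d.\ entries that are uniform on $L=[0,1]$ in the first case and exponential on $L=[0,\infty)$ in the second. In the second case, dividing by the coordinate sum gives a uniform point of $P_V$, so this only helps the estimator.

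\textbf{Separation.} Let $\varphi=(V-V')S_J$, which is centered. The sampled point lies outside $P_{V'}$ whenever $S_i+\varphi_i<0$ for some $i\in I$. Given $S_J$, this has probability at least $c\min(1,\Xi)$, where $\Xi=\sum_i(\varphi_i)_-$. By (F1), $\E\,\Xi\ge ckt$. Also $\norm{\Xi}_2\le2kt$ and $\min(1,\Xi)\ge\Xi-\Xi^2$. Hence $\vol(P_V\setminus P_{V'})\ge c_1kt\vol(P_V)$ whenever $kt$ is below a small constant. Take $kt=3\eps/c_1$. Then no set has error at most $\eps$ for two of the bodies.

\textbf{Information.} Let $f$ be the density of $S_i$, and let $\pi$ be the projection onto $L$. Define a product reference law whose coordinates in $I$ have density proportional to $f(\pi(x))e^{-\mathrm{dist}(x,L)/t}$, and whose other coordinates have density $f$. Each normalizing constant is at most $1+2t$. Since $T_V$ preserves the coordinate sum, the log-likelihood ratio of $x=T_VS$ against this law is at most
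\[
2kt+(1+1/t)\sum_{i\in I}\mathrm{dist}(x_i,L).
\]
Because $f\le1$, we have $\E\,\mathrm{dist}(x_i,L)\le\frac12\E\ip{v_i}{S_J}^2\le t^2/2$. The relative entropy per point is therefore at most $3kt$. Fano's inequality gives $3Nkt\ge\frac12\log M-\log2$, and so $N\ge cn^2/\eps$.
\end{IEEEproof}

\section{Extensions}\label{sec:ext}

The reduction to independent sources is special to simplices and parallelepipeds. We now replace it by a geometric condition.

\begin{definition}
A polytope $P\subset\R^n$ is \emph{$\gamma$-balanced} if, for every facet $F$, the cone from the centroid of $P$ over $F$ has volume at least $(\gamma/n)\vol(P)$.
\end{definition}

Equivalently, if $\ell\ge0$ is the affine function of a facet, scaled to have mean $1$, then the density of $\ell(X)$ at $0$ is at least $\gamma$. The class is therefore closed under invertible affine maps and Cartesian products, and every product of simplices is $1/2$-balanced. A polytope whose affine symmetries act transitively on its $m$ facets is $n/m$-balanced. This covers all Birkhoff polytopes, with $\gamma=4/9$.

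\begin{theorem}\label{thm:balanced}
For every $\gamma>0$ there are a constant $a$ and an algorithm with the following property. Given uniform points of a $\gamma$-balanced polytope and $0<\eps<1$, it uses at most $(n/\eps)^a$ points and operations. With probability at least $0.9$, it outputs a polytope of error at most $\eps$.
\end{theorem}

The exponent $a$ comes from a compactness argument and is not explicit. This theorem, unlike the earlier ones, uses the Kannan--Lov\'asz--Simonovits conjecture, proved in the recent preprints \cite{bkl,bk}:
\begin{itemize}
\item[(F5)] A log-concave vector $X$ satisfies $\mathrm{Var}f(X)\le C\norm{\mathrm{Cov}X}\,\E\norm{\nabla f(X)}^2$ for all locally Lipschitz $f$, with $C$ absolute.
\end{itemize}

The search on the sphere is replaced by the following lemma. It again preconditions the data and reads a direction from a cumulant, now of bounded but unknown order.

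\begin{lemma}\label{lem:net}
For each $\delta\in(0,1)$ there is a procedure that, given samples from a log-concave density $\nu$ on $\R^n$, outputs an affine function $g$ in time $n^{O_\delta(1)}$. For every fixed affine $\ell$ that is nonnegative on the support and has $\E_\nu\ell=1$, we have $\norm{g-\ell}_\nu\le\delta$ with probability at least $n^{-O_\delta(1)}$.
\end{lemma}

Constant accuracy no longer identifies a facet, because distinct facets may be almost parallel. Repeating Lemma \ref{lem:net} at each of logarithmically many scales would take superpolynomial time. We show that the linear program skips all but a bounded number of scales.

From now on, constants may depend on $\gamma$. Put $\zeta=\eps/(20n^2)$. A procedure is \emph{efficient} if it runs in time $(n/\eps)^{O(1)}$ and succeeds with probability $(n/\eps)^{-O(1)}$. Fix an interior point $o$ and a facet, and let $\ell$ vanish on the facet with $\ell(o)=1$. Define
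\[
J(t)=\mu(\ell\le t)/t.
\]
A \emph{$t$-cap} is an intersection $K$ of two halfspaces such that $\mu(K\triangle\{\ell\le t\})\le\mu(\ell\le t)/100$. We write $\mu_K=\mu(\cdot\mid K)$.

\begin{lemma}\label{lem:rounds}
There are constants $0<\alpha<t_0\le1/2$ such that the following statements hold whenever $d_\mu(o)\le\alpha/2$.
\begin{itemize}
\item[(a)] We have $c\le J(t)\le C$ for $0<t\le t_0$, and $\norm{1-\ell}_\mu\le t_0/\alpha$.
\item[(b)] Given an affine $\hl$ and a number $\sigma\in[\zeta,2t_0/\alpha]$ with $\norm{\hl-\ell}_\mu\le\sigma$, an efficient procedure finds an $(\alpha\sigma/2)$-cap.
\item[(c)] Let $K$ be a $t$-cap with $\alpha\zeta/2\le t\le t_0$, and let $d_{\mu_K}(z)\le1/100$. Let $\hl$ be affine with $\hl(o)=1$, $\hl(z)\le\ell(z)$ and $\mu(\hl<0)\le\alpha^2\zeta$. If $\sigma:=\norm{\hl-\ell}_\mu>\zeta$, then $\alpha\sigma<t$, and
\[
J(s)\le0.8\,J(t)\quad\text{for all }s\in[\alpha\sigma/2,\alpha\sigma].
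\]
\end{itemize}
\end{lemma}

\begin{IEEEproof}[Proof of Theorem \ref{thm:balanced}]
Draw a set $X_0$ of $O(n)$ points. With probability $0.99$, its mean $o$ satisfies $d_\mu(o)\le\alpha/2$.

A \emph{trial} starts from $\hl=1$ and $\sigma=t_0/\alpha$, and proceeds in rounds. A round first finds a cap $K$ by Lemma \ref{lem:rounds}(b). It estimates the mean $z$ of $\mu_K$ by rejection sampling. It then solves \eqref{eq:lp} with $D=z-o$ and a fresh $X_1$, which gives a new $\hl$ with $\hl(z)\le\ell(z)$. Finally, it draws a random power of two in $[\zeta,2t_0/\alpha]$ as the next $\sigma$. The number of rounds is chosen at random up to a constant, and the trial returns the last $\hl$. A trial that exceeds its time budget is discarded.

Fix a facet. By Lemma \ref{lem:cut}, a polynomial $|X_1|$ makes the hypotheses of (c) hold with constant probability. If the new error exceeds $\zeta$, then with probability $\Omega(1/\log(1/\zeta))$ the next $\sigma$ lies between that error and twice that error. In this case the next cap has a scale at which $J$ is smaller by a factor of $0.8$. By (a), this can happen only a bounded number of times. Hence a trial returns $\hl$ with $\norm{\hl-\ell}_\mu\le\zeta$ with probability $(n/\eps)^{-O(1)}$, and this bound persists if $X_1$ is enlarged.

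There are at most $n/\gamma$ facets, so $M=(n/\eps)^{O(1)}$ trials find all of them with probability $0.99$. Take $|X_1|$ so large that, by Lemma \ref{lem:cut}, with probability $0.99$ every returned halfspace cuts off at most $\eps/(2M)$ of $\mu$. Their intersection $\hat P$ then misses at most $\eps/2$ of $P$.

By (F4), the estimate of a facet $F$ satisfies $|\hl|\le(n+1)\zeta$ on $F$. So $\hat P$ lies in the dilation of $P$ about $o$ by the factor $(1-(n+1)\zeta)^{-1}$. This dilation has volume at most $(1+\eps/2)\vol(P)$.
\end{IEEEproof}

\section{Conclusion}\label{sec:concl}

Simplices and parallelepipeds can be learned in polynomial time from $\Theta(n^2/\eps)$ points, so computation costs at most a constant factor in sample size. The $\ell_4$ objective locates the facets, and linear programming estimates them at the optimal rate. Higher cumulants extend the approach to all balanced polytopes.

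We have not optimized the running times. The question of \cite{gr} remains open for polytopes with facets of very small weight. It would also be useful to know whether the optimal sample size survives a constant fraction of corrupted points.

\appendices

\section{Proofs for Section \ref{sec:geometry}}

\begin{IEEEproof}[Proof of Lemma \ref{lem:conc}]
For $d\le1000$, Chebyshev's inequality suffices. For larger $d$, we use Tikhomirov's theorem \cite{tik} with eight moments. If $U\in\R^k$ is centered and isotropic, $\sup_{\norm{v}=1}\E\ip{v}{U}^8\le b$, and $N\ge2k$, then with probability at least $1-1/k$,
\[
\Bigl\|\frac1N\sum_jU_jU_j^\top-I\Bigr\|\le C\Bigl(\frac1N\max_j\norm{U_j}^2+b^{1/4}\sqrt{k/N}\Bigr).
\]
Apply it to $S$, and to $z$ normalized by its covariance \eqref{eq:pop}, whose eigenvalues lie in $[7/5,5]$. In both cases $b\le C$ by (F3).

By (F3) again, $\E(\norm{S}^2-d)^8\le Cd^4$. So with probability $0.995$, we have $\max_j\norm{S_j}^2\le d+CN^{1/8}\sqrt d$. Dividing by $N$ gives at most $C\sqrt{d/N}$. Since $\norm{z}_F^2\le\norm{S}^4+d$, we also get $\max_j\norm{z_j}_F^2/N\le C(d^2+N^{1/4}d)/N\le C\tau$.
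\end{IEEEproof}

\section{Proofs for Section \ref{sec:opt}}

\begin{IEEEproof}[Proof of Lemma \ref{lem:search}]
Condition on \eqref{eq:geometry}, and assume that $Q=I$. The eigenvalues of $\cK$ are within $\eta$ of $\{0,1\}$. So $\Pi$ has rank $d$ and $\norm{\Pi-\cD}\le2\eta$. Put $\lambda=\sqrt{\log(100d)}$.

\textbf{Good starting matrices.} Call $G$ \emph{good for $i$} if
\[
G_{ii}\ge3\lambda,\qquad|G_{kk}|\le2\lambda\ \ (k\ne i),\qquad\norm{G}_F\le C\sqrt d.
\]
The diagonal of $G$ is Gaussian, with variances at most $1$ and covariance matrix within $2\eta$ of $I$. Hence $G_{ii}\in[3\lambda,3\lambda+1]$ with probability at least $cd^{-7}$.

Given such a value, each other $G_{kk}$ has mean at most $\lambda/10$ in absolute value, so $|G_{kk}|>2\lambda$ with probability at most $2/(100d)$. Also, $\norm{G}_F^2$ equals $G_{ii}^2/\mathrm{Var}(G_{ii})$ plus an independent $\chi^2_{d-1}$ variable. Thus $G$ is good for $i$ with probability at least $cd^{-7}$.

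With probability $0.99$, Step 2 therefore draws a good matrix for every $i$. Select the first one for each $i$. These $d$ matrices are independent of the sample that defines $\cK'$.

\textbf{The gradient step.} Fix a selected $G$. For a fresh sample, write $W=YY^\top-I=\cA(z)+\Delta$, where $\Delta=A^2-I$, and put $\omega=\ip{G}{W}$. By \eqref{eq:pop},
\[
\E\,\omega W=\cA(2\,\Id+\kappa\cD)\cA(G)+\ip{G}{\Delta}\Delta.
\]
We have $\norm{\cA-\Id},\norm{\Delta}\le3\eta/\sqrt d$ and $\norm{\Delta}_F\le3\eta$. Hence $\norm{\E\cK'(G)-\cD(G)}\le C\eta$.

For the fluctuation we use \cite[Theorem A.1]{cgt} after symmetrization. For $N$ i.i.d.\ symmetric $d\times d$ matrices $H_j$ and $r\ge\max(2,2\log d)$, it gives
\[
\Bigl(\E\Bigl\|\frac1N\sum_jH_j-\E H\Bigr\|^r\Bigr)^{1/r}\le C\sqrt{r\norm{\E H^2}/N}+\frac{Cr}N\bigl(\E\max_j\norm{H_j}^r\bigr)^{1/r}.
\]
Take $H=\omega W$ and $r=2\lambda^2$. By (F3), $\norm{\omega}_s\le Cs^2\sqrt d$ and $(\E\norm{W}^s)^{1/s}\le Cs^2d$ for $s\ge2$. For a unit $v$, we have $\norm{Wv}\le\norm{Y}|\ip{Y}{v}|+1$. So the Cauchy--Schwarz inequality gives $\norm{\E H^2}\le Cd^2$.

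Since $N_0\ge d^2/\eta^2$, the first term is at most $C\eta\lambda$. The second is at most
\[
Cr^5d^{3/2}N_0^{-1+1/r}\le C\eta\,r^5d^{-1/2}\le C\eta.
\]
By Markov's inequality, $\norm{\cK'(G)-\cD(G)}\le C\eta\lambda$ except with probability $e^{-r}=(100d)^{-2}$. We take a union bound over the $d$ selected matrices.

\textbf{Conclusion.} The top eigenvector of $\cD(G)$ is $q_i$, with spectral gap at least $\lambda$. By the Davis--Kahan theorem, $\ip{h}{q_i}^4\ge1-C\eta^2\ge1-\eta$. By Theorem \ref{thm:geometry}, this $h$ passes the test on $\Phi$, and every vector that passes lies near some $\pm q_k$. For small $\eta$, the test on inner products keeps exactly one vector per index.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma \ref{lem:central}]
With probability $0.99$, we have $d_\mu(o)\le\sqrt\eta$. For a kept $h$, write $R^{-1}h=B\beta$, where $\beta=A^{-1}Q^\top h$. Both $\beta$ and $AQ^\top h$ are within $3\sqrt\eta$ of the same signed basis vector $\pm e_i$.

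For a parallelepiped, use coordinates in which $P=[-\sqrt3,\sqrt3]^n$. The directions are $\pm\beta$, and $\norm{o}\le\sqrt\eta$. The two rays meet the hyperplanes $x_i=\pm\sqrt3$ within $C\sqrt\eta$ of the centroids of these facets. The facets are isotropic, so the points are central for small $\eta$. Also $w_F\ge(1-\sqrt\eta)/(2n)$.

For a simplex, $\xi$ is a combination of independent exponentials with coefficient vector $AQ^\top h$. Its third central moment is $2\sum_k(AQ^\top h)_k^3$, which has the sign of $\pm e_i$ and magnitude at least $1$. The estimator in Step 3 is unbiased with variance $O(1/N_0)$. So all signs are right with probability $0.99$, and we may assume that $\norm{\beta-e_i}\le3\sqrt\eta$.

Let $s(x)$ be $d=n+1$ times the barycentric coordinates of $x$. Then $\norm{s(o)-\mathbf1}\le d_\mu(o)$, which gives $w_F\ge(1-\sqrt\eta)/d$. The facet $F=\{s_i=0\}$ has centroid $\mathbf1-\frac dn(e_i-\mathbf1/d)$. On its hyperplane, $d_F$ is at most the Euclidean distance to this centroid.

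Here $t=\sum_k\beta_k$, so $|t|\le2\sqrt d$. In the coordinates $s$, the direction $to-u$ is a positive multiple of
\[
-(\beta-t\mathbf1/d)+t\,(s(o)-\mathbf1)/d.
\]
The first bracket is the orthogonal projection of $\beta$ onto $\mathbf1^\perp$. So this vector is within $5\sqrt\eta$ of $-(e_i-\mathbf1/d)$. The ray therefore meets $\{s_i=0\}$ within $C\sqrt\eta$ of the centroid of $F$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma \ref{lem:cut}]
Campi and Garatti \cite{cg} consider a linear objective in $n$ variables, a fixed convex domain, and $N$ i.i.d.\ convex constraints. They assume that every finite set of constraints leaves a feasible region with nonempty interior and a unique solution, possibly after tie-breaking. They prove that the solution violates a fresh constraint with probability more than $p$ only on an event of probability at most $\Prob(\mathrm{Bin}(N,p)<n)$.

Here the constraints from $X_0$ define a compact domain, since $o$ is interior to the convex hull of $X_0$. The point $y=0$ is always strictly feasible. The Chernoff bound completes the proof.
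\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma \ref{lem:volume}]
Fix $F$ and drop the subscript. Let $m$ and $\sigma$ be the mean and standard deviation of $\hl$ on $F$, and let $s=\norm{\hl}_F$ be its $L^2$ norm for the uniform law on $F$. Centrality gives $m\le\sigma/10$, and therefore $m-\sigma/5\le-s/11$. By (F1), $\hl\le m-\sigma/5$ on at least a fraction $1/e-1/5>1/6$ of $F$.

A uniform point of the cone over $F$ is $o+r(y-o)$, where $y$ is uniform on $F$ and $r^n$ is independent and uniform on $[0,1]$. At this point $\hl$ equals $1-r+r\hl(y)$. Hence
\[
p\ge\frac w6\bigl(1-(1+s/11)^{-n}\bigr)\ge\frac w6\cdot\frac{ns}{11+ns}.
\]
Since $p\le w/300$, this implies $ns\le1/4$, and then $nws\le68p$.

By (F4), $|\hl|\le ns\le1/4$ on $F$. Along the ray through $y\in F$, the estimated halfspace ends at $r=1/(1-\hl(y))$. So the part of the estimate that lies outside $P$, in the infinite cone over $F$, has relative volume at most
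\[
w\,\E_F\bigl(e^{2n|\hl|}-1\bigr)\le w\int_0^\infty2ne^{2nx}e^{1-x/s}\,dx\le11\,nws\le748p.
\]
These cones cover $\R^n$. Summing over $F$ and adding the cut-off mass $\sum_Fp_F$ proves the lemma.
\end{IEEEproof}

\section{Proofs for Section \ref{sec:ext}}\label{app:ext}

\begin{IEEEproof}[Proof of Lemma \ref{lem:net}]
In this proof, constants depend only on $\delta$. In the first three steps, $X$ is a centered log-concave vector with $cI\preceq\mathrm{Cov}X\preceq CI$, and $u$ is a unit vector with $\ip{u}{X}\le L$ almost surely, for a constant $L$. Let $\Lambda(\theta)=\log\E e^{\ip{\theta}{X}}$. The cumulant tensors are $T_p=\nabla^p\Lambda(0)$, and brackets denote contraction. For $p\ge2$ they are unchanged by translation, so the procedure need not know the mean.

\textbf{A large cumulant.} Consider the centered log-concave laws on $(-\infty,L]$ with variance in $[c,C]$. They form a weakly compact set, on which every moment is continuous by (F1). None of them is Gaussian, so each has a nonzero cumulant of order at least $3$. By compactness, there are constants $p_0$ and $b>0$ such that $|T_p[u^{\otimes p}]|\ge b$ for some $3\le p\le p_0$.

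\textbf{Norms of cumulants.} We use the Appell tensors
\[
A_j(x)=\nabla_\theta^j\,e^{\ip{\theta}{x}-\Lambda(\theta)}\big|_{\theta=0},
\]
as in \cite{ll,bkl,bk}. They have mean zero for $j\ge1$. For a symmetric tensor $U$, we have $\partial_i\ip{U}{A_j}=j\ip{U[e_i]}{A_{j-1}}$. Induction with (F5) gives $\norm{\ip{U}{A_j}}_2\le C_j\norm{U}_F$.

Let $\E_\theta$ denote expectation under the tilted law. For a polynomial $f$ and $j\ge1$, the $j$-th derivative of $\E_\theta f$ at $0$ is $\E fA_j$. Its Frobenius norm is therefore at most $C_j\,\sd(f)$. Taking $f=\ip{v}{x}$ proves the first of the bounds
\begin{equation}\label{eq:flat}
\norm{T_p[v]}_F\le C_p\norm{v},\qquad\norm{T_p[M]}_F\le C_p\norm{M}_F.
\end{equation}
For the second, take $f=x^\top Mx$, so that $\sd(f)\le C\norm{M}_F$ by (F5). Differentiate the identity
\[
\ip{M}{\nabla^2\Lambda}=\E_\theta f-\nabla\Lambda^\top M\nabla\Lambda
\]
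$p-2$ times at $0$. Each term coming from the last product is $M$ multiplied on both sides by flattened cumulants. These have bounded operator norm by the first bound.

\textbf{A correlated direction.} Guess $p$. With $n^{O(1)}$ samples, compute a symmetric estimate $\hat T$ that is within $b/2$ of $T_p$ in Frobenius norm with probability $1/2$. It also satisfies \eqref{eq:flat}, with larger constants. Draw a standard Gaussian vector $\xi$, and view $\hat T[\xi]$ as an $n\times n^{p-2}$ matrix. Write $\xi=su+\xi'$ with $\xi'\perp u$.

For fixed $n_1\times n_2$ matrices $M_k$ and independent standard Gaussians $\xi_k$, \cite[Theorem 1.5]{tropp} gives
\[
\Prob\Bigl(\Bigl\|\sum_k\xi_kM_k\Bigr\|\ge x\Bigr)\le(n_1+n_2)e^{-x^2/(2v)},\qquad v=\max\Bigl(\Bigl\|\sum_kM_kM_k^\top\Bigr\|,\Bigl\|\sum_kM_k^\top M_k\Bigr\|\Bigr).
\]
For $\hat T[\xi']$, the two bounds in \eqref{eq:flat} give $v\le C$. So $\norm{\hat T[\xi']}\le C\sqrt{\log n}$ with probability $1/2$. Independently, $s\ge(16C/b)\sqrt{\log n}$ with probability $n^{-O(1)}$.

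On these events, $M=\hat T[\xi]/s$ is within $b/16$ of $\hat T[u]$ in operator norm. Since $\norm{\hat T[u]}_F\le C$, only a bounded number of singular values of $M$ exceed $b/8$. Also $\norm{M}\le C$ and $\norm{M^\top u}\ge b/2-b/16$. So $u$ has a projection of length at least $c$ on the span of the corresponding left singular vectors. Pick one of boundedly many top left singular vectors of $\hat T[\xi]$ at random, with a random sign. With overall probability $n^{-O(1)}$, this unit vector $v$ satisfies $\ip{v}{u}\ge\rho$, for a constant $\rho>0$.

\textbf{Amplification.} Precondition $\nu$ from samples. With probability $1/2$, its covariance then lies between $I/2$ and $2I$, and its mean $\bar x$ has norm at most a chosen small constant. Write $\ell=1-\ip{a}{x-\bar x}$. By (F1), $\norm{a}\le C$, so $\ip{a}{x}\le C$ on the support.

Start from $w=0$. Suppose that $\delta/4<\norm{a-w}\le\norm{a}$. Condition $\nu$ on the event $\ip{w}{x}\ge-\norm{w}$. This event contains $\bar x$, so it has probability at least $1/e$. The conditional law is log-concave with bounded second moments. Its one-dimensional marginals have bounded densities, so its covariance is bounded below.

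On its support, $\ip{a-w}{x}\le C$. Thus the previous steps apply with $u=(a-w)/\norm{a-w}$ and $L=C/\delta$. The update $w\leftarrow w+\rho\delta v/4$ reduces $\norm{a-w}^2$ by at least $(\rho\delta/4)^2$.

After a bounded number of successful updates, which we guess, $\norm{a-w}\le\delta/4$. Then $g=1-\ip{w}{x}$ satisfies $\norm{g-\ell}_\nu\le\delta$, provided $\norm{\bar x}$ was chosen small enough.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma \ref{lem:rounds}]
We choose $t_0$ first and $\alpha$ second, both sufficiently small. Constants depend on $\alpha$ only in the proof of (b).

\textbf{Part (a).} By (F1), $\sd(\ell)\le C\E\ell$. For small $\alpha$, it follows that $\E\ell\in[1/2,2]$. The density of $\ell$ is at least $\gamma/2$ at $0$ and at least $c$ at the mean. By log-concavity, it is at least $c$ on $[0,1/2]$. Hence $c\le\sd(\ell)\le C$, the density is at most $C$, and (a) follows.

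We also record a tail bound. Let $\varphi$ be affine with $\norm{\varphi}_\mu\le\sigma$. In isotropic coordinates for a two-dimensional marginal that determines $\ell$ and $\varphi$, we have $|\varphi|\le\sigma\sqrt{1+\norm{x}^2}$, and $\{0\le\ell\le t\}$ is a strip of width at most $Ct$. So (F2) gives
\begin{equation}\label{eq:tail}
\mu(\ell\le t,\ |\varphi|\ge r\sigma)\le Ct\,e^{-cr}\qquad(t>0,\ r\in\R).
\end{equation}

\textbf{Part (b).} Let $t=\alpha\sigma/2$, $\varphi=\hl-\ell$ and $K_1=\{\hl\le r_0\sigma\}$, for a large constant $r_0$. By \eqref{eq:tail}, $K_1$ contains all but a fraction $1/200$ of $\{\ell\le t\}$. In particular, $\mu(K_1)\ge c\sigma$, so we can sample $\nu=\mu_{K_1}$ by rejection.

On $K_1\cap\{j\sigma\le\ell\le(j+1)\sigma\}$ we have $|\varphi|\ge(j-r_0)\sigma$. Summing \eqref{eq:tail} over $j$ gives $\mu(K_1)\le C\sigma$ and $\int_{K_1}\ell\,d\mu\le C\sigma^2$. Thus $m=\E_\nu\ell\le C\sigma$.

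Apply Lemma \ref{lem:net} to $\nu$ and $\ell/m$, and guess $\hat m$ within $\delta\sigma$ of $m$ from a grid of constant size. On success, $\norm{\hat mg-\ell}_\nu\le C\delta\sigma$. The set $K=K_1\cap\{\hat mg\le t\}$ differs from $K_1\cap\{\ell\le t\}$ by mass at most
\[
\mu\bigl(|\ell-t|\le\sqrt\delta\,\sigma\bigr)+\mu(K_1)\,\nu\bigl(|\hat mg-\ell|>\sqrt\delta\,\sigma\bigr)\le C\sqrt\delta\,\sigma.
\]
For a small constant $\delta$, the set $K$ is a $t$-cap.

\textbf{Part (c).} Let $\varphi=\hl-\ell$ and $H=\{\varphi>-\alpha\sigma\}$. We show that $H$ misses a constant fraction of $\{\ell\le t\}$, but almost none of $\{\ell\le s\}$.

We first claim that
\begin{equation}\label{eq:anti}
\mu(\ell\le t,\ |\varphi|\le\alpha\sigma)\le\mu(\ell\le t)/100.
\end{equation}
Write $\varphi=\beta(\ell-1)+\psi$, where $\psi$ is uncorrelated with $\ell$. Since $\psi(o)=0$, we have $\norm{\psi}_\mu\le2\,\sd(\psi)$. There are two cases.
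\begin{itemize}
\item[$\circ$] If $\sd(\psi)\ge\sqrt\alpha\,\sigma$, the density bound (F2) for $(\ell,\psi)$ makes the left side at most $C\sqrt\alpha\,t$.
\item[$\circ$] Otherwise $|\beta|\ge c\sigma$, and the event forces $|\psi|\ge c\sigma$. By \eqref{eq:tail}, the left side is at most $Cte^{-c/\sqrt\alpha}$.
\end{itemize}
In both cases, \eqref{eq:anti} holds for small $\alpha$.

Since $\varphi(z)\le0$ and $d_{\mu_K}(z)\le1/100$, (F1) gives $\mu_K(\varphi\le0)\ge1/e-1/100>0.35$. Combining this with \eqref{eq:anti} and the definition of a cap,
\begin{equation}\label{eq:miss}
\mu(\{\ell\le t\}\cap H)\le0.7\,\mu(\ell\le t).
\end{equation}

Let $f$ be the density of $\ell$ under the restriction of $\mu$ to $H$. It is log-concave and at most $C$. The halfspace $H$ contains the centroid, because $|\E\varphi|\le d_\mu(o)\,\sigma<\alpha\sigma$. So $\int f\ge1/e$. The density and tail bounds for $\ell$ then give a point $x_1\ge c_1$ with $f(x_1)\ge c_1$, where $c_1$ depends only on $\gamma$. For $0\le x\le y\le t_0$, interpolation between $x$ and $x_1$ yields
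\[
f(y)\ge(c_1/C)^{t_0/c_1}f(x)\ge f(x)/1.1,
\]
provided $t_0$ is small. Therefore $\frac1s\int_0^sf\le\frac{1.1}t\int_0^tf$ for $s\le t$.

Now let $\alpha\zeta/2\le s\le\min(\alpha\sigma,t)$. Outside $H$, the inequality $\ell<s$ forces $\hl<0$. Hence, by \eqref{eq:miss} and part (a),
\[
J(s)\le\frac1s\int_0^sf+\frac{\alpha^2\zeta}s\le0.77\,J(t)+2\alpha\le0.8\,J(t).
\]
This is impossible for $s=t$, so $\alpha\sigma<t$. Since $\sigma>\zeta$, the bound applies to every $s\in[\alpha\sigma/2,\alpha\sigma]$.
\end{IEEEproof}

\end{document}
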